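# Lie algebras of cohomological dimension one are virtually free

Claude

*Autonomous unpublished manuscript*

## Introduction

Stallings devised pregroups [1] while working on Serre's question whether a torsion-free, virtually free group is free. That work led to the theorem that groups of cohomological dimension one are free [2, 3]. Dunwoody [4] later showed that a finitely generated group of rational cohomological dimension one is virtually free.

How much of this holds for Lie algebras? A free Lie algebra has cohomological dimension one, and Bourbaki [5] asked about the converse. The converse holds for positively graded algebras, and for two-generator algebras by Feldman [6]. It fails in characteristic $p>2$, by an example of Mikhalev, Umirbaev and Zolotykh [7]. See [8] for an account of the problem. For a general algebra of cohomological dimension one, we know of no earlier result that gives a nonzero free ideal, or even a nonzero abelian quotient.

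We prove that, in characteristic zero, **every finitely generated Lie algebra of cohomological dimension one has a free ideal of finite codimension**. We also prove a version in characteristic $p$, and we show that over any field such an algebra is residually nilpotent. We do not prove that the algebra itself is free. What remains of Bourbaki's question for finitely generated algebras is the analogue of Serre's question, in codimension one (5.4).

Stallings's method is to intersect almost invariant sets with their translates. We replace these intersections by a quadratic expression in derivations, which we call the *corner*. It is a Hopf-algebra form of Van den Bergh's bracket of double derivations [9]. The corner has bounded degree, whereas the elements of a sufficiently deep ideal have large degree. The corner is therefore invisible on such an ideal, and this forces the ideal to be free. Lemma (1) adapts Quillen's argument for filtered Noetherian rings [10] to a situation with no Noetherian hypothesis. Lemma (4) is related to the structure theorems for coassociative derivations, as in [11].

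## 1. Definitions and statement of the theorem

**1.1. Definition.** The ground field $k$ is arbitrary, and modules are left modules. For a Lie algebra $L$, let $U(L)$ be its enveloping algebra, with coproduct $\Delta$, counit $\varepsilon$ and augmentation ideal $I(L)$. We write $\operatorname{cd}L\le1$ if $I(L)$ is projective. Equivalently, $H^2(L,M)=0$ for every module $M$. The terms of the lower central series are denoted by $\gamma_cL$.

**1.2. Definition.** A *primitive subalgebra* of $U(L)$ is a subalgebra $H$ generated by primitive elements. Let $K$ be the space of all primitive elements of $H$. In characteristic zero, $K\subset L$ and $H=U(K)$. In characteristic $p$, the space $K$ is a restricted Lie algebra and $H$ is its restricted enveloping algebra.

In both cases the Poincaré–Birkhoff–Witt theorem applies. The ordered monomials $y^\alpha$ in a basis of $K$ form a basis of $H$, the exponents being less than $p$ in characteristic $p$. Moreover
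$$\Delta y^\alpha=\sum_{\beta\le\alpha}\binom{\alpha}{\beta}\,y^\beta\otimes y^{\alpha-\beta},$$
and all these coefficients are nonzero. The algebra $H$ is free, on either side, over each primitive subalgebra that it contains. We write $H^+=HK$ for the augmentation ideal, and $\Delta u=\sum u_{(1)}\otimes u_{(2)}$.

**1.3. Definition.** Let $G$ be a vector space. A *derivation* is a linear map $e:H\to H\otimes G$ such that $e(1)=0$ and $e|_{H^+}$ is $H$-linear. Thus $e[x,y]=x\,e(y)-y\,e(x)$ for $x,y\in K$. Define
$$\nabla:H\otimes G\to(H\otimes G)\otimes(H\otimes G),\qquad \nabla(u\otimes g)=\sum e(u_{(1)})\otimes(u_{(2)}\otimes g),$$
and let $\tau$ exchange the two factors $H\otimes G$. The *corner* of $e$ is the map
$$\Theta_e(q)=\nabla(eq)+\tau\nabla(eq)-(e\otimes e)\Delta q\qquad(q\in H^+).$$
The last term vanishes when $q$ is primitive. We call $e$ *flat* if $\Theta_e=0$.

We shall prove the following.

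(1) *For every Lie algebra $L$, finitely generated projective $U(L)$-modules are stably free. If $\operatorname{cd}L\le 1$, then $P\ne I(L)P$ for every nonzero projective module $P$.*

(2) *The corner of a derivation is $H$-linear, for the diagonal action on its target.*

(3) *Let $L$ be generated by $n$ elements, and let $d$ split the resulting surjection $U(L)^n\to I(L)$. For each $b$ there is an ideal $N$, with $L/N$ nilpotent, such that for every $x\in N\setminus[N,N]$ the image of $dx$ in $U(L/N)^n$ has degree at least $b$.*

(4) *Let $e$ be flat, and let $H_0$ be generated by $K\cap\ker e$. Then $H$ is generated by the primitive elements $x$ with $ex\in H_0\otimes G$.*

(5) *Let $L$ be finitely generated, with $\operatorname{cd}L\le1$. Then $L$ is residually nilpotent. It has an ideal $N$, with $L/N$ nilpotent and finite-dimensional, such that $U(N)$ is a free associative algebra on primitive elements. In characteristic zero, $N$ is a free Lie algebra. In every characteristic, $[N,N]$ is a free Lie algebra.*

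Statement (5) is the main theorem, and the others are lemmas for it.

## 2. Lemmas (1) (2) (3)

**2.1.** *If $\operatorname{cd}L\le1$, then every primitive subalgebra $H$ of $U(L)$ is left hereditary. In particular, every Lie subalgebra $K$ of $L$ has $\operatorname{cd}K\le1$.*

*Proof:* As an $H$-module, $I(L)$ is projective, and it is the direct sum of $H^+$ and a free module. So $H^+$ is projective. For any $H$-module $X$, the sequence
$$0\to H^+\otimes X\to H\otimes X\to X\to0,$$
with diagonal actions, is then a projective resolution. ∎

**2.2.** *Let $L$ be any Lie algebra, and let $P$ be a finitely generated projective $U(L)$-module. Then $P$ is stably free. If $P\neq0$, then $P\ne I(L)P$.*

*Proof:* Put $U=U(L)$, with its usual filtration $U_{\le j}$, and let $R=\bigoplus_j U_{\le j}h^j$ be the Rees algebra. It is connected and graded, and $h$ is a central non-zero-divisor. We have $R/(h-1)=U$, and $R/(h)$ is the symmetric algebra $S=S(L)$.

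Write $P=U^m\pi$, where $\pi$ is an idempotent matrix with entries in $U_{\le s}$. Let $\Lambda,\Lambda'\subset R^m$ be the Rees modules of $U^m\pi$ and $U^m(1-\pi)$, for the induced filtrations. Right multiplication by $h^s\pi$ defines a homogeneous map
$$R^m\to(R/h^sR)^m.$$
An element $uh^j$ lies in its kernel exactly when $u\pi\in U_{\le j}^m$. So the kernel is $\Lambda\oplus\Lambda'$. Let $M$ be the image.

Recall that a module is *coherent* if it is finitely generated and all its finitely generated submodules are finitely presented. Coherent modules are closed under extensions, finitely generated submodules and cokernels. The polynomial ring $S$ is coherent over itself, and hence over $R$. Therefore $(R/h^sR)^m$ is coherent, and so are $M$ and the quotients $h^iM/h^{i+1}M$.

Each of these quotients is thus a finitely presented graded $S$-module. Its presentation involves only finitely many variables, so it has a finite free resolution over $S$, by Hilbert's syzygy theorem. Also $S$ has the resolution $0\to R\to R\to S\to0$. It follows that $\operatorname{Tor}^R_*(k,M)$ has finite total dimension. The same then holds for $\Lambda\oplus\Lambda'$, and so for $\Lambda$.

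The minimal graded free resolution of $\Lambda$ therefore has finite length and finitely generated terms. Let $\chi$ be its Euler characteristic. Neither $h$ nor $h-1$ is a zero-divisor on $\Lambda$ or on a free module.

Setting $h=0$, we get a finite free resolution of $\operatorname{gr}P\subset S^m$. So $\chi$ is the rank of $\operatorname{gr}P$, which is positive if $P\ne0$. Setting $h=1$, we get a finite free resolution of $P$, which splits. So $P\oplus U^a\cong U^{a+\chi}$ for some $a$, and $\dim P/I(L)P=\chi$. ∎

**2.3. Lemma (1).** *If $\operatorname{cd}L\le1$ and $P$ is a nonzero projective $U(L)$-module, then $P\ne I(L)P$. In particular, $L\ne[L,L]$ unless $L=0$.*

*Proof:* By Albrecht's theorem [12], a projective module over a semihereditary ring is a direct sum of finitely generated modules. Apply 2.1 and 2.2. For the last assertion, take $P=I(L)$ and use $I(L)/I(L)^2=L/[L,L]$. ∎

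**2.4. Lemma (2).** *For every derivation $e$, the map $\Theta_e$ is $H$-linear.*

*Proof:* Let $x$ be primitive. Then $e(xu)=x\,e(u)+\varepsilon(u)e(x)$ for all $u\in H$. Hence, for $w\in H\otimes G$ and $q\in H^+$,
$$\nabla(xw)=x\cdot\nabla w+ex\otimes w,$$
$$(e\otimes e)\Delta(xq)=x\cdot(e\otimes e)\Delta q+ex\otimes eq+eq\otimes ex .$$
Take $w=eq$. The extra terms cancel in $\Theta_e(xq)$, leaving $x\cdot\Theta_e(q)$. ∎

**2.5. Definition.** For the rest of this section, and in Section 4, let $L$ be generated by $x_1,\dots,x_n$, with $\operatorname{cd}L\le1$. Put $U=U(L)$. Choose a module section $d=(d_1,\dots,d_n):I(L)\to U^n$, so that
$$q=\sum_i d_i(q)\,x_i\qquad(q\in I(L)).$$
Setting $d(1)=0$ makes $d$ a derivation, with $G=k^n$.

For an ideal $K$ of $L$, let $d_K$ be $d$ followed by the reduction $U^n\to U(L/K)^n$. There is a standard exact sequence [13, Chapter VII]
$$0\to K/[K,K]\to U(L/K)\otimes_U I(L)\to I(L/K)\to0 .$$
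Since $d$ is split injective on $I(L)$, the map $d_K$ induces an injective homomorphism of $L$-modules
$$K/[K,K]\to U(L/K)^n.$$
We say that $K$ is *$b$-deep* if $L/K$ is nilpotent and $d_Kx$ has degree at least $b$ for every $x\in K\setminus[K,K]$. The degree is the usual one in $U(L/K)$. Note that $L/K$ is then finite-dimensional.

**2.6. Lemma (3).** *For every $b\geq 0$ there is a $b$-deep ideal.*

*Proof:* The ideal $L$ is $0$-deep. Suppose that $K$ is $b$-deep.

The classes in $K/[K,K]$ whose image under $d_K$ has degree at most $b$ form a finite-dimensional subspace $E$. The powers of $I(L/K)$ have zero intersection, because $L/K$ is nilpotent. So for large $m$, the submodule $I(L)^m\cdot(K/[K,K])$ meets $E$ trivially. Let $N$ be its preimage in $K$. Then $N$ is an ideal, $L/N$ is nilpotent, and $A=K/N$ is abelian. We show that $N$ is $(b+1)$-deep.

Let $x\in N\setminus[N,N]$, and put $v=d_Nx$, which is nonzero. If $x\notin[K,K]$, then $d_Kx$ has degree greater than $b$. Since $d_Kx$ is a reduction of $v$, so does $v$.

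Suppose now that $x\in[K,K]$. Let $\mathfrak a$ be the augmentation ideal of the polynomial ring $U(A)$. Use a Poincaré–Birkhoff–Witt basis $a^\alpha t^\beta$ of $U(L/N)$, in which the factors from $A$ come first. Then $W=U(L/N)^n$ is a free $U(A)$-module, and
$$\mathfrak a^rW/\mathfrak a^{r+1}W=S^r(A)\otimes U(L/K)^n.$$
Let $r$ be the largest integer with $v\in\mathfrak a^rW$.

Let $Y$ be the $U(A)$-submodule of $W$ generated by $d_N(K)$. The formula $d[y,y']=y\,dy'-y'\,dy$ shows that $d_N[K,K]\subset\mathfrak aY$. In particular $r\ge1$.

Choose elements $y_\lambda\in K$ lifting a basis of $K/[K,K]$. The elements $d_Ny_\lambda$ generate $Y$ modulo $\mathfrak aY$, and hence modulo $\mathfrak a^{r+1}Y$. So
$$v\equiv\sum_\lambda s_\lambda\,d_Ny_\lambda \pmod{\mathfrak a^{r+1}W},\qquad s_\lambda\in U(A).$$
The $d_Ky_\lambda$ are linearly independent. Comparing terms of lowest $\mathfrak a$-adic order, we see that every $s_\lambda$ lies in $\mathfrak a^r$. The class of $v$ in $S^r(A)\otimes U(L/K)^n$ is therefore a nonzero element of $S^r(A)\otimes d_K(K)$.

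Every nonzero element of $d_K(K)$ has degree at least $b$. So $v$ involves a monomial $a^\alpha t^\beta$ with $|\alpha|=r$ and $|\beta|\ge b$. Its degree is at least $b+1$. ∎

## 3. Lemma (4)

We first record three consequences of the coproduct formula in 1.2.

**3.1.** *Let $H_0\subset H$ be primitive subalgebras, with spaces of primitive elements $K_0\subset K$.*

*(a) The primitive elements of the coalgebra $H/HK_0$ are the classes of the elements of $K$.*

*(b) If $\Delta u-u\otimes1-1\otimes u\in H_0\otimes H_0$, then $u\in H_0+K$.*

*(c) Let $f:H\to V$ be a linear map that vanishes on $1$ and on $HK_0$, and is injective on $K/K_0$. For any $H_0$-module $T$, the map*
$$H\otimes_{H_0}T\to V\otimes(H\otimes_{H_0}T),\qquad u\otimes z\mapsto\sum f(u_{(1)})\otimes(u_{(2)}\otimes z),$$
*has kernel $1\otimes T$. In particular, $(f\otimes1)\Delta u=0$ implies $u\in H_0$.*

*Proof:* Choose an ordered basis of $K$ consisting of elements $s_i$ followed by a basis of $K_0$. Then $H=\bigoplus_\alpha s^\alpha H_0$.

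The classes of the $s^\alpha$ form a basis of $H/HK_0$, with the coproduct given in 1.2. This proves (a).

For (b), consider a basis monomial of degree at least two that involves some $s_i$. Its coproduct contains a nonzero multiple of $s_i\otimes(\text{the remaining monomial})$, and no other basis monomial contributes this term. So such monomials cannot occur in $u$.

In (c), the map is well defined because $f(HK_0)=0$, and it kills $1\otimes T$. Suppose that $\sum s^\alpha\otimes z_\alpha$ has top degree $r\ge1$. The part of its image whose second factor has degree $r-1$ is
$$\sum_{|\alpha|=r}\ \sum_i\alpha_i\,f(s_i)\otimes(s^{\alpha-1_i}\otimes z_\alpha).$$
This is nonzero, since the $f(s_i)$ are independent. The last assertion is the case $T=H_0$. ∎

**3.2. Lemma (4).** *Let $e:H\to H\otimes G$ be a flat derivation. Put $K_0=K\cap\ker e$, and let $H_0$ be the subalgebra generated by $K_0$. Put*
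$$K_1=\{x\in K: ex\in H_0\otimes G\},\qquad M=e(K_1).$$
*Then $M$ is an $H_0$-submodule of $H_0\otimes G$, the space $K_1$ generates $H$, and $H^+/HK_0\cong H\otimes_{H_0}M$.*

*Proof:* The derivation $e$ vanishes on $H_0$ and on $HK_0$. In particular $K_0$ is the space of all primitive elements of $H_0$. For $c\in K_0$ and $x\in K_1$ we have $e[c,x]=c\,ex$. So $M\cong K_1/K_0$ is an $H_0$-module.

Let $A$ be the subalgebra generated by $K_1$, and put $K'=A\cap K$. Then $Q=e(A^+)=AM$ lies in $A\otimes G$. Consider the maps
$$A\otimes_{H_0}M\longrightarrow A^+/AK_0\xrightarrow{\ e\ }Q. \tag{$*$}$$
The first is onto. The composite is bijective, because $A$ is free over $H_0$. So both maps are isomorphisms, and it only remains to prove that $K'=K$.

For primitive $x$, flatness says that the tensor $\nabla(ex)$ is antisymmetric. We use this twice.

*Step 1: If $x\in K$ and $ex\in A\otimes G$, then $x\in K'$.*

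The tensor $\nabla(ex)$ lies in $Q\otimes(A\otimes G)$. By antisymmetry, it lies in $Q\otimes Q$. Now
$$(A\otimes G)/Q=A\otimes_{H_0}T,\qquad\text{where } T=(H_0\otimes G)/M.$$
Apply 3.1(c) to $H_0\subset A$, with $f=e$. It shows that the class of $ex$ lies in $1\otimes T$. Thus
$$ex=eq+w,\qquad q\in A^+,\quad w\in H_0\otimes G.$$
Since $\nabla w=0$, the tensor $\nabla(eq)=\nabla(ex)$ is antisymmetric. The equation $\Theta_e(q)=0$ now gives $(e\otimes e)\Delta q=0$.

By $(*)$, the map $e$ is injective on $A^+/AK_0$. So the class of $q$ in $A/AK_0$ is primitive. By 3.1(a), there is $x'\in K'$ with $eq=ex'$. Then $e(x-x')=w$, so $x-x'\in K_1$ and $x\in K'$.

*Step 2: $K'=K$.*

Let $H_{\le m}$ be the span of the basis monomials of degree at most $m$, and put $W_m=A+H_{\le m}$. Suppose that $K'\neq K$. Choose $x\in K\setminus K'$ with $ex\in W_m\otimes G$ and with $m$ as small as possible. By Step 1, $m\ge1$. Write
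$$ex=v+v',\qquad v\in H_{\le m}\otimes G,\quad v'\in A\otimes G.$$

Since $e(1)=0$, the second factor of $\nabla v$ lies in $H_{\le m-1}\otimes G$. Both factors of $\nabla v'$ lie in $A\otimes G$. So the second factor of $\nabla(ex)$ lies in $W_{m-1}\otimes G$. By antisymmetry, so does its first factor. Subtracting $\nabla v'$, we find that the first factor of $\nabla v$ lies in $W_{m-1}\otimes G$.

Let $Z$ be the subcoalgebra of $H$ generated by the coefficients of $v$. What we have just shown is that
$$e(Z)\subset W_{m-1}\otimes G .$$

Suppose that $Z\not\subset A$, and choose $u\in Z\setminus A$ of least degree. Then $\Delta u-u\otimes1-1\otimes u\in A\otimes A$. By 3.1(b), $u=u'+z$ with $u'\in A$ and $z\in K\setminus K'$. But then $ez=eu-eu'$ lies in $W_{m-1}\otimes G$, contrary to the choice of $m$.

So $Z\subset A$, and $ex\in A\otimes G$. This contradicts Step 1. ∎

## 4. The Main Theorem

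We keep the notation of 2.5. Fix an integer $\kappa\ge0$ such that
$$\Theta_d(x_i)\in\sum_{r+s\le\kappa}U_{\le r}^n\otimes U_{\le s}^n\qquad(i=1,\dots,n).$$
The number $\kappa$ is chosen before any ideal. By Lemma (2),
$$\Theta_d(q)=\sum_i\Delta(d_iq)\,\Theta_d(x_i)\qquad(q\in I(L)). \tag{$**$}$$

**4.1. Definition.** Let $N$ be an ideal of finite codimension. Choose elements $t_1,t_2,\dots$ of $L$ lifting a basis of $L/N$. Then $U=\bigoplus_\alpha U(N)t^\alpha$. Let $\pi_j$ be the projection onto the terms with $|\alpha|=j$; it is $U(N)$-linear. Let $F_j$ be the sum of the terms with $|\alpha|\le j$. Since $N$ is an ideal,
$$F_rF_s\subset F_{r+s},\qquad \Delta F_j\subset\sum_{r+s=j}F_r\otimes F_s.$$

Let $\mathfrak n$ be the space of primitive elements of $U(N)$. In characteristic zero it is $N$. Put
$$\mathfrak n_j=\{x\in\mathfrak n: dx\in F_j^n\},$$
and let $H_j$ be the subalgebra generated by $\mathfrak n_j$. Since $F_j$ is a $U(N)$-module, $d(H_j)\subset F_j^n$. So $\mathfrak n_j$ is the space of all primitive elements of $H_j$. The $H_j$ increase, and their union is $U(N)$.

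**4.2.** *For $j>\kappa$, the map $e=\pi_jd$ is a flat derivation of $H_j$, and $\mathfrak n_j\cap\ker e=\mathfrak n_{j-1}$.*

*Proof:* Identify $\pi_j(U^n)$ with $U(N)\otimes G$, where $G$ is the sum of $n$ copies of the span of the $t^\alpha$ with $|\alpha|=j$. The assertion about the kernel is clear.

Let $x\in\mathfrak n_j$. By $(**)$, the tensor $\Theta_d(x)$ has total degree at most $j+\kappa$ for the filtration $F$. Hence
$$(\pi_i\otimes\pi_j)\,\Theta_d(x)=0\qquad\text{for all } i\ge j.$$
Since $x$ is primitive, $\Theta_d(x)=\nabla(dx)+\tau\nabla(dx)$.

For $u\in U(N)$, the element $(1\otimes\pi_j)\Delta(ut^\alpha)$ equals $\Delta(u)(1\otimes t^\alpha)$ if $|\alpha|=j$, and is zero if $|\alpha|<j$. Therefore
$$(\pi_i\otimes\pi_j)\nabla(dx)=(\pi_id\otimes1)\Delta(ex),$$
where $\Delta$ acts on the coefficients of $ex$ in $U(N)$.

Take first $i>j$. The first factor of $\tau\nabla(dx)$ lies in $F_j^n$, so $\pi_i$ kills it. Thus $(\pi_id\otimes1)\Delta(ex)=0$ for all $i>j$. Apply 3.1(c) to $H_j\subset U(N)$, with $f=(\pi_id)_{i>j}$. It gives $ex\in H_j\otimes G$. So $e$ restricts to a derivation $H_j\to H_j\otimes G$.

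Now take $i=j$. The equation says precisely that $\Theta_e(x)=0$. Since $\mathfrak n_j$ generates the module $H_j^+$, Lemma (2) gives $\Theta_e=0$. ∎

By Lemma (4), for each $j>\kappa$ we have
$$H_j^+/H_j\mathfrak n_{j-1}\cong H_j\otimes_{H_{j-1}}M_j, \tag{$\dagger$}$$
where $M_j$ is a submodule of a free $H_{j-1}$-module. By 2.1, $M_j$ is projective.

**4.3.** *If $b\ge\kappa$ and $N$ is $(b+1)$-deep, then $\mathfrak n_b=0$.*

*Proof:* By $(\dagger)$, the module $H_j\mathfrak n_{j-1}$ is a direct summand of $H_j^+$ for every $j>b$. Induce to $U(N)$, which is free over $H_j$, and take the union over $j$. We find that $X=U(N)\mathfrak n_b$ is a direct summand of $I(N)$. By 2.1, $X$ is projective.

The map $d_N$ vanishes on $I(N)^2$, and it is injective on $I(N)/I(N)^2=N/[N,N]$. For $x\in\mathfrak n_b$, the element $d_Nx$ has degree at most $b$. Since $N$ is $(b+1)$-deep, this forces $x\in I(N)^2$.

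So $X\subset I(N)^2$. As $X$ is a direct summand of $I(N)$, it follows that $X=I(N)X$. Lemma (1), applied to $N$, gives $X=0$. ∎

**4.4.** *If $N$ is $(\kappa+1)$-deep, then $U(N)$ is a free associative algebra on a set of primitive elements.*

*Proof:* We construct increasing sets $Y_j\subset\mathfrak n_j$, for $j\ge\kappa$, such that $Y_j$ freely generates $H_j$. By 4.3, $H_\kappa=k$, and we take $Y_\kappa$ empty.

Suppose that $Y_{j-1}$ has been chosen. Projective modules over a free associative algebra are free [14], so $M_j$ is a free $H_{j-1}$-module. Adjoin to $Y_{j-1}$ primitive elements whose images under $\pi_jd$ form a basis of $M_j$, and call the result $Y_j$. By Lemma (4), $Y_j$ generates the algebra $H_j$. By $(\dagger)$, it is a basis of the module $H_j^+$.

Suppose that a nonzero noncommutative polynomial in $Y_j$ vanishes in $H_j$, and choose one of least degree. It has no constant term, so it has the form $\sum_y f_y\,y$. Each $f_y$ then vanishes in $H_j$ and has smaller degree, which is a contradiction. So $Y_j$ generates $H_j$ freely. The union of the $Y_j$ is the required set. ∎

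**4.5. Theorem.** *Let $L$ be a finitely generated Lie algebra over a field, with $\operatorname{cd}L\le1$. Then $L$ is residually nilpotent. It has an ideal $N$, with $L/N$ nilpotent and finite-dimensional, such that $U(N)$ is a free associative algebra on primitive elements. In characteristic zero, $N$ is a free Lie algebra. In every characteristic, $[N,N]$ is a free Lie algebra.*

*Proof:* Let $N$ be $(\kappa+1)$-deep, as provided by Lemma (3). By 4.4, $U(N)=k\langle Y\rangle$ with $Y$ primitive. Let $\Phi$ be the Lie algebra generated by $Y$. It is free on $Y$.

In characteristic zero, the primitive elements of $k\langle Y\rangle$ form exactly $\Phi$, so $N=\Phi$. In characteristic $p$, they are spanned by $\Phi$ and the iterated $p$-th powers of its elements. The identity $[x^p,y]=(\operatorname{ad}x)^py$ then shows that $[N,N]\subset\Phi$. Subalgebras of free Lie algebras are free, by the theorem of Shirshov and Witt [15]. So $[N,N]$ is free in both cases.

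Finally, let $x\in L$ be nonzero. Choose $b\ge\kappa$ with $dx\in U_{\le b}^n$, and let $N'$ be a $(b+1)$-deep ideal. If $x$ belonged to $N'$, it would lie in the space $\mathfrak n_b$ attached to $N'$, which is zero by 4.3. So $x$ survives in the nilpotent quotient $L/N'$. ∎

**4.6. Corollary.** *In characteristic zero, if $L$ is finitely generated and $\operatorname{cd}L\le1$, then $\gamma_cL$ is free for all large $c$.*

*Proof:* For large $c$, it is a subalgebra of the free Lie algebra $N$. ∎

## 5. Examples

**5.1.** In characteristic $p>2$, the algebra
$$\langle x,y,z\mid x+[y,z]+(\operatorname{ad}x)^pz=0\rangle$$
has cohomological dimension one and is not free [7]. So in positive characteristic the passage to an ideal cannot be avoided. Theorem 4.5 shows that every finitely generated example of this kind has a free ideal with solvable quotient.

**5.2.** By 2.1 and 2.3, a Lie algebra of cohomological dimension one has no nonzero perfect subalgebra. In particular, it is not a non-abelian simple algebra. This holds over every field and needs no finiteness hypothesis.

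**5.3.** Let $L$ be finitely generated, with $\operatorname{cd}L\le1$, and put $r=\dim L/[L,L]$. Since $H_2(L,k)=0$, the algebra $L$ has the same nilpotent quotients as the free Lie algebra of rank $r$ [16]. By 4.5, $L$ therefore embeds in the completion of that free algebra.

If $r=1$, it follows that $L$ is one-dimensional. If $L$ is generated by $r$ elements, then the kernel of $U(L)^r\to I(L)$ is a projective module $P$ with $P=I(L)P$. It vanishes by Lemma (1), and the last paragraph of the proof of 4.4 shows that $L$ is free. These two cases together contain Feldman's theorem on two-generator algebras.

**5.4.** In characteristic zero, the following statements are equivalent. Here an algebra is *locally free* if its finitely generated subalgebras are free.

(i) Every finitely generated Lie algebra of cohomological dimension one is free.

(ii) Every such algebra that has a locally free ideal of codimension one is free.

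Clearly (i) implies (ii). Assume (ii), and let $L$ and $N$ be as in 4.5. Since $L/N$ is nilpotent and finite-dimensional, there is a chain of ideals
$$L=L_0\supset L_1\supset\dots\supset L_m=N,$$
each of codimension one in the preceding one. The ideal $L_m$ is locally free. Suppose that $L_{i+1}$ is locally free, and let $B\subset L_i$ be a finitely generated subalgebra. Either $B\subset L_{i+1}$, or $B\cap L_{i+1}$ is a locally free ideal of codimension one in $B$. In both cases $B$ is free, the second by 2.1 and (ii). So $L_i$ is locally free. By descending induction, $L$ is free.

We have not proved (ii). It is the Lie counterpart of the question of Serre that gave rise to [1].
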